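\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Blow-up between the Self-similar and Pseudo-conformal Rates for Mass Critical Hartree Equations}
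\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study blow-up for the mass critical Hartree equation
\[
i\partial_tu+\Delta u-V(x)u+\big(|x|^{-2}*|u|^2\big)u=0\ \ \hbox{in}\ \R^d,
\]
where $V$ is bounded, even and smooth near the origin, so that it may be zero or a steep potential well of any depth. Let $N^*$ be the critical mass and $\nu_d=\frac12+\sqrt{(d+4)/(8d)}$. We prove that if $d\ge5$, then for every $\nu\in(\frac12,\nu_d]$ there is an $H^1$ solution of mass $2N^*$ with $\|\nabla u(t)\|_2\sim|t|^{-\nu}$ as $t\nearrow0$. These rates lie strictly between the self-similar and the pseudo-conformal ones, and their exponents accumulate at the self-similar value $\frac12$. If $d=3$, every $\nu\ge\nu_3$ occurs. For $V=0$ we also obtain global solutions without radiation whose kinetic energy tends to zero if $d\ge5$, and grows at an arbitrarily large polynomial rate if $d=3$.
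\end{abstract}

\section{Introduction}

Since the work of Cazenave and Lions \cite{CL}, constrained minimizers of Hartree energies have been studied as a source of stable standing waves. In the mass critical case the underlying evolution is
\begin{equation}\label{eq}
i\partial_tu+\Delta u-V(x)u+\Big(\int_{\R^d}\frac{|u(t,y)|^2}{|x-y|^2}dy\Big)u=0\ \ \hbox{in}\ \R^d,\ \ d\ge3.
\end{equation}
It conserves the mass $N=\|u\|_2^2$ and the energy
\[
E(u)=\int_{\R^d}\big(|\nabla u|^2+V|u|^2\big)dx-\frac12\int_{\R^d}\int_{\R^d}\frac{|u(x)|^2|u(y)|^2}{|x-y|^2}dxdy.
\]
For steep potential wells $V=\lambda g$, Guo, Luo and Wang \cite{GLW} showed that the minimization of $E$ is governed by a mass $N^*$ which does not depend on the well. If $N<N^*$, minimizers exist once the well is deep enough, and all $H^1$ solutions of \eqref{eq} are global. If $N>N^*$, the energy is unbounded from below and solutions may collapse. The basic question in this second regime is at which rates they do so.

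Two rates are built into \eqref{eq}. By the local theory, a solution which blows up at time $T$ satisfies the self-similar lower bound $\|\nabla u(t)\|_2\ge c(T-t)^{-1/2}$ near $T$. For $V=0$, the pseudo-conformal transform of a standing wave blows up at the rate $(T-t)^{-1}$.

For the local equation $i\partial_tu+\Delta u+|u|^{4/d}u=0$, these two rates are separated by a gap near the critical mass. Under a spectral property, Merle and Rapha\"el \cite{MR,R} proved that a blow-up solution of slightly supercritical mass either follows the log-log law
\[
\|\nabla u(t)\|_2\sim\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{1/2}
\]
or satisfies $\|\nabla u(t)\|_2\ge c(T-t)^{-1}$. At arbitrary mass, Kwak and Kwon \cite{KK} recently excluded the self-similar rate, and obtained the log-log correction for radial solutions. The colliding bubbles of Martel and Rapha\"el \cite{MaR} blow up at the rate $|\log(T-t)|/(T-t)$, again outside the gap. Exponents in $(\frac12,1)$ do appear when a lower order term breaks the scaling, and that term then fixes the exponent \cite{LMR}.

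For \eqref{eq} with $V=0$, the log-log law was observed numerically in \cite{YRZ}, and minimal mass blow-up was shown to be pseudo-conformal in \cite{GY,MMZ}. In dimension four, Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed further solutions with the pseudo-conformal rate. In the same dimension, G\'omez, Schmid and Wu \cite{GSW} constructed multisolitons and the corresponding collision blow-up, and Schmid and Wu \cite{SW} treated soliton clusters. We know of no $H^1$ solution of either scale invariant equation whose blow-up exponent lies in $(\frac12,1)$.

The purpose of this paper is to show that the Hartree equation in dimensions $d\ge5$ has a whole interval of such exponents, reaching down to $\frac12$. We assume that
\begin{itemize}
\item[$\rm(M).$] $V\in L^\infty(\R^d)$ is real, $V(-x)=V(x)$, and $V$ is $C^\infty$ in a neighborhood of $0$.
\end{itemize}
This allows $V=0$, and also wells such as $V=\lambda(1-e^{-|x|^2})$ for every $\lambda>0$.

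To state our results, let $Q>0$ be the radial ground state of
\begin{equation}\label{Q}
-\Delta Q+Q-\big(|x|^{-2}*Q^2\big)Q=0\ \ \hbox{in}\ \R^d.
\end{equation}
It is smooth and decays exponentially \cite{MV}. It satisfies $\|Q\|_2^2=\|\nabla Q\|_2^2=N^*$, and it is an optimizer of the inequality
\begin{equation}\label{GN}
\int_{\R^d}\int_{\R^d}\frac{|u(x)|^2|u(y)|^2}{|x-y|^2}dxdy\le\frac2{N^*}\|\nabla u\|_2^2\|u\|_2^2,
\end{equation}
see \cite{GY,GLW}. Let $\cJ x=(-x_2,x_1,0,\dots,0)$ be the generator of rotations in the $(x_1,x_2)$-plane, and set
\[
\nu_d:=\frac12+\sqrt{\frac{d+4}{8d}}.
\]
Thus $\nu_3\approx1.04$, $\nu_4=1$, and $0.85<\nu_d<1$ for $d\ge5$. We call an exponent $\nu$ \emph{admissible} if
\[
d\ge5\ \hbox{ and }\ \tfrac12<\nu\le\nu_d,\qquad\hbox{or}\qquad d=3\ \hbox{ and }\ \nu\ge\nu_3.
\]
For such $\nu$ there are unique $\omega\ge0$ and $a>0$ with
\begin{equation}\label{omega}
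\nu(1-\nu)=\frac{(d-4)(1+4\omega^2)}{8d},\qquad a^2=\frac{2N^*}{1+4\omega^2}.
\end{equation}

\begin{thm}\label{thm1}
Suppose $V$ satisfies $\rm(M)$ and $\nu$ is admissible. Then there exist $t_0<0$ and an even solution $u\in C([t_0,0);H^1(\R^d))$ of \eqref{eq}, with $\|u\|_2^2=2N^*$ and $xu(t)\in L^2(\R^d)$, such that
\begin{equation}\label{rate}
\lim_{t\nearrow0}|t|^{2\nu}\|\nabla u(t)\|_2^2=2N^*,\qquad \lim_{t\nearrow0}|t|^{-1}\|xu(t)\|_2^2=2N^*a.
\end{equation}
More precisely, there are $\delta>0$ and functions $\ell(t)>0$, $z(t)\in\R^d$, $\gamma(t)\in\R$ with
\begin{equation}\label{law}
\ell(t)=|t|^\nu\big(1+O(|t|^\delta)\big),\qquad z(t)=\sqrt{a|t|}\,\big(e^{-\omega(\log|t|)\cJ}e_1+O(|t|^\delta)\big),
\end{equation}
such that
\begin{equation}\label{dec}
u(t,x)=\frac{e^{i\gamma}}{\ell^{d/2}}\Big[Q\Big(\frac{x-z}{\ell}\Big)+Q\Big(\frac{x+z}{\ell}\Big)\Big]+\xi(t,x),\qquad \|\xi\|_2+\ell\|\nabla\xi\|_2\le C|t|^{\nu-\frac12}.
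\end{equation}
\end{thm}

Hence for $d\ge5$ the exponent $\frac12$ in the self-similar lower bound is optimal, and no analogue of the Merle--Rapha\"el gap holds at mass $2N^*$. The solutions leave no remainder, since $|u(t)|^2\rightharpoonup2N^*\delta_0$. The rate is selected by the solution itself and does not depend on $V$.

Theorem \ref{thm1} comes from the following mechanism. Two ground states at $\pm z$ attract each other, and each one feels the tidal field of the other. We shall see that, to leading order,
\begin{equation}\label{model}
\ddot z=-\frac{N^*}2\frac z{|z|^4},\qquad \ddot\ell=-\frac{(d-4)N^*}{4d}\frac{\ell}{|z|^4}.
\end{equation}
The first equation has collisions along logarithmic spirals with $|z|^2=a|t|$, where $a$ varies continuously with the angular momentum. Along them the second equation is of Euler type, and its indicial equation is \eqref{omega}. The factor $d-4$ comes from $\Delta|x|^{-2}=-2(d-4)|x|^{-4}$. It vanishes in the dimension treated in \cite{GSW,SW}, where our proof gives $\nu=1$ for every $\omega$. We do not know whether exponents in $(\nu_d,1)$ occur for $d\ge5$, or whether any exponent in $(\frac12,1)$ occurs for $d=3,4$.

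Our second result concerns the behavior of global solutions as $t\to\infty$.

\begin{thm}\label{thm2}
Suppose $V=0$ and $\nu$ is admissible. Then there exist $t_1>0$ and a solution $v\in C([t_1,\infty);H^1(\R^d))$ of \eqref{eq} with mass $2N^*$ such that, as $t\to\infty$,
\[
t^{2-2\nu}\|\nabla v(t)\|_2^2\to2N^*,\qquad t^{-1}\|xv(t)\|_2^2\to2N^*a,\qquad e^{-it\Delta}v(t)\rightharpoonup0\ \hbox{ in }L^2(\R^d).
\]
In particular:
\begin{enumerate}
\item[\rm(i).] If $d\ge5$, then $v(t)\to0$ in $L^q(\R^d)$ for $2<q\le\frac{2d}{d-2}$, although $v$ has no radiation part.
\item[\rm(ii).] If $d=3$, then for every $\kappa\ge\nu_3-1$ there is a forward global solution with $\|\nabla v(t)\|_2\sim t^\kappa$.
\end{enumerate}
\end{thm}

The solutions in (i) do not scatter, and they contain no soliton of fixed size. So they cannot be resolved into standing or traveling waves and a free wave.

The closest earlier constructions are those of \cite{GSW} and of Krieger, Martel and Rapha\"el \cite{KMR}. From \cite{KMR} we take the use of multipole expansions of arbitrary order, combined with a localized energy--momentum functional. The backward compactness argument goes back to Merle \cite{M}, and energy estimates at a collapsing scale were developed by Rapha\"el and Szeftel \cite{RS}. The new feature here is that the scale is driven by the interaction. To capture this, we fix the mass of each bubble exactly, and this constraint determines the equation for $\ell$ at every order. Mass conservation then controls the one direction of the linearized operator which cannot be removed by modulation. The only recent result we use is the nondegeneracy of $Q$, proved for all $d\ge3$ by Gu and Yang \cite{GY}.

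In Section 2 we construct approximate solutions of arbitrary order and solve the equations for their parameters. In Section 3 we prove uniform backward estimates and deduce Theorems \ref{thm1} and \ref{thm2}.

\section{Existence of Approximate Solutions}

Throughout the paper $\nu$ is a fixed admissible exponent and $\theta:=\nu-\frac12>0$. We write $\cS$ for the Schwartz space, $\Lambda=\frac d2+y\cdot\nabla$, and
\[
(f,g)=\re\int f\bar g,\qquad \cK[f]=|x|^{-2}*f,\qquad D(f,g)=\int\cK[f]\,g,\qquad \cN(u)=\cK[|u|^2]u.
\]
Hardy's inequality gives $D(|f|^2,|g|^2)\le C\|f\|_2^2\|\nabla g\|_2^2$. By the Cauchy--Schwarz inequality in the double integral, it follows that for every permutation $(i,j,k,l)$ of $(1,2,3,4)$,
\begin{equation}\label{quad}
D(|f_1f_2|,|f_3f_4|)\le C\|f_i\|_2\|f_j\|_2\|\nabla f_k\|_2\|\nabla f_l\|_2.
\end{equation}
Hence $\cN$ is locally Lipschitz on $H^1$ and on $H^2$, with $\|\cN(u)\|_{H^k}\le C\|\nabla u\|_2^2\|u\|_{H^k}$ for $k=0,1,2$, and
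\begin{equation}\label{lip}
\|\cN(u)-\cN(v)\|_2\le C\big(\|\nabla u\|_2^2+\|\nabla v\|_2^2\big)\|u-v\|_2.
\end{equation}
Since $-\Delta+V$ has domain $H^2$ and form domain $H^1$, equation \eqref{eq} is locally well posed in $H^1$. Solutions continue as long as their $H^1$ norm is bounded, and $H^2$ data give solutions in $C(H^2)\cap C^1(L^2)$, see \cite{C}.

The linearization of \eqref{Q} at $Q$ is the real linear symmetric operator
\[
Lf=-\Delta f+f-\cK[Q^2]f-2\cK[Q\re f]Q.
\]
By \cite[Theorem 1.1]{GY} and by scaling, respectively, we have for every $d\ge3$
\begin{equation}\label{ker}
\ker L={\rm span}_\R\{iQ,\partial_1Q,\dots,\partial_dQ\},\qquad L\Lambda Q=-2Q.
\end{equation}
Put $\psi_0=iQ$, $\psi_k=y_kQ$ for $1\le k\le d$, and $\psi_{d+1}=|y|^2Q$. The matrix of scalar products of these functions with $iQ,\partial_1Q,\dots,\partial_dQ,\Lambda Q$ is diagonal and invertible. Its last entry is $(|y|^2Q,\Lambda Q)=-\|yQ\|_2^2$. We begin with two standard consequences of \eqref{ker}, cf. \cite{W}.

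\begin{lem}\label{linear}
\begin{enumerate}
\item If $F\in\cS$ is orthogonal to $\ker L$, then the solution $f\perp\ker L$ of $Lf=F$ belongs to $\cS$ and depends continuously on $F$.
\item There are $c,C>0$ such that for all $f\in H^1(\R^d)$,
\begin{equation}\label{coer}
(Lf,f)\ge c\|f\|_{H^1}^2-C(f,Q)^2-C\sum_{k=0}^{d+1}(f,\psi_k)^2.
\end{equation}
\end{enumerate}
\end{lem}

\noindent{\bf Proof.} 1. The operator $L$ is a relatively compact perturbation of $1-\Delta$, so $f$ exists, and it lies in every $H^k$ by elliptic regularity. Then $Q\re f\in\cS$. For $\varphi\in\cS$, all derivatives of $\cK[\varphi]$ are $O(\langle y\rangle^{-2})$. Thus $f=(1-\Delta)^{-1}(\cK[Q^2]f+\tilde F)$ with $\tilde F\in\cS$. Since $(1-\Delta)^{-1}$ preserves the spaces $\langle y\rangle^{-m}H^k$, each use of this identity gains two powers of decay. Hence $f\in\cS$, and continuity follows from the closed graph theorem.

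2. By \eqref{GN}, $Q$ minimizes the energy with $V=0$ at mass $N^*$. So $(Lf,f)\ge0$ whenever $(f,Q)=0$. If equality holds, then $Lf\in\R Q$, and \eqref{ker} gives $f\in\ker L+\R\Lambda Q$. If also $(f,\psi_k)=0$ for all $k$, then $f=0$. Since $(Lf,f)-\|f\|_{H^1}^2$ is weakly continuous on $H^1$, the form is coercive on the orthogonal complement of $Q,\psi_0,\dots,\psi_{d+1}$. This implies \eqref{coer}. \qed

\medskip
We describe a pair of bubbles by parameters $p=(z,w,\ell,\beta,\gamma)$, where $z\in\R^d\setminus\{0\}$ is a position, $w\in\R^d$ its velocity, $\ell>0$ a scale, $\beta\in\R$ its velocity, and $\gamma\in\R$ a phase. Set
\begin{equation}\label{slow}
r=|z|,\quad n=\frac zr,\quad \eta=rw,\quad \sigma=\frac{r^2\beta}\ell,\quad q=(r,n,\eta,\sigma),\quad \eps=\frac\ell r.
\end{equation}
The variable $\eps$ will be small, and $q$ will stay in the compact set
\[
\mathcal P=[0,r_0]\times\mathbb S^{d-1}\times\{|\eta|\le C_0\}\times\{|\sigma|\le C_0\}.
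\]
Here $r_0\le\frac12$ is such that $V$ is smooth on $\{|x|<3r_0\}$, and $C_0=C_0(d,\nu)$ is large.

Suppose we are given functions $A(\eps,q)\in\R^d$ and $B(\eps,q)\in\R$, and a profile $U(\eps,q;y)$ supported in $\{|\eps y|\le\frac12\}$. Define
\begin{equation}\label{ansatz}
\begin{gathered}
\bR(p;x)=R(x)+R(-x),\qquad R(x)=\ell^{-d/2}e^{i\Theta}U(\eps,q;y),\\
y=\frac{x-z}\ell,\qquad \Theta=\gamma+\frac12w\cdot(x-z)+\frac\beta{4\ell}|x-z|^2=\gamma+\frac\eps2\eta\cdot y+\frac{\eps^2\sigma}4|y|^2.
\end{gathered}
\end{equation}
The two terms of $\bR$ have disjoint supports, contained in the balls $\{|x\mp z|\le r/2\}$. We let the parameters evolve by
\begin{equation}\label{ode}
\dot z=w,\quad \dot w=\frac A{r^3},\quad \dot\ell=\beta,\quad \dot\beta=\frac{\ell B}{r^4},\quad \dot\gamma=\Gamma:=\frac1{\ell^2}+\frac{|w|^2}4+\frac G{r^2},
\end{equation}
where $G=\frac{N^*}4-r^2V(rn)$. Along \eqref{ode}, the derivative $r^2\frac d{dt}$ acts on functions of $(\eps,q)$ as the vector field
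\[
\begin{split}
\cD={}&(\sigma-n\cdot\eta)\eps\partial_\eps+(n\cdot\eta)r\partial_r+\big(\eta-(n\cdot\eta)n\big)\cdot\nabla_n\\
&+\big((n\cdot\eta)\eta+A\big)\cdot\nabla_\eta+\big(2(n\cdot\eta)\sigma-\sigma^2+B\big)\partial_\sigma.
\end{split}
\]
Note that $\cD$ does not lower the order of vanishing in $\eps$.

Along \eqref{ode} we have $2\nabla\Theta=\dot z+\dot\ell y$ and
\[
\partial_t\Theta+|\nabla\Theta|^2=\dot\gamma-\frac{|w|^2}4+\frac\ell2\dot w\cdot y+\frac\ell4\dot\beta|y|^2.
\]
It follows that
\begin{equation}\label{Psi}
\Psi(p):=\ell^2\big(i\partial_t\bR+\Delta\bR-V\bR+\cN(\bR)\big)
\end{equation}
is the sum of $\ell^{-d/2}e^{i\Theta}\cE(y)$ and its reflection in the origin, where
\begin{equation}\label{profile}
\cE=i\eps^2\cD U+\Delta U-U+\cN(U)+\Big(\Phi-\eps^2G-\frac{\eps^3}2A\cdot y-\frac{\eps^4}4B|y|^2\Big)U
\end{equation}
and
\begin{equation}\label{Phi}
\Phi=\eps^2\int_{\R^d}\frac{|U(y')|^2}{|2n+\eps(y+y')|^2}dy'-\eps^2r^2V(rn+\eps ry).
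\end{equation}
We fix a radial $\chi\in C_0^\infty(\R^d)$ with $0\le\chi\le1$, $\chi=1$ for $|y|\le\frac14$, and $\chi=0$ for $|y|\ge\frac12$.

\begin{prop}\label{approx}
For every integer $J\ge4$ there exist $\eps_J>0$ and smooth functions $A$, $B$, $U$ as above, defined for $0<\eps\le\eps_J$ and $q\in\mathcal P$, with the following properties.
\begin{enumerate}
\item $A$ and $B$ are polynomials in $\eps$ with smooth coefficients on $\mathcal P$, and their constant terms are
\begin{equation}\label{AB}
A_0=-\frac{N^*}2n-2r^3\nabla V(rn),\qquad B_0=-\frac{(d-4)N^*}{4d}-\frac2dr^4\Delta V(rn).
\end{equation}
\item $\|U\|_2^2=N^*$, and $U-Q$, $\eps\partial_\eps U$ and $\nabla_qU$ are $O_J(\eps^4)$ in $\cS$.
\item $\|\cE\|_{H^1}\le\eps^J$.
\end{enumerate}
\end{prop}

\noindent{\bf Proof.} We first work with formal power series in $\eps$, whose coefficients are smooth maps from $\mathcal P$ to $\cS$. We replace $|2n+\eps(y+y')|^{-2}$ and $V(rn+\eps ry)$ by their Taylor series in $\eps$, and impose no support condition. Since
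\[
|2n+h|^{-2}=\frac14-\frac14n\cdot h+\frac14(n\cdot h)^2-\frac1{16}|h|^2+O(|h|^3),
\]
the choice $U=Q$ gives
\[
\Phi=\eps^2G+\frac{\eps^3}2A_0\cdot y+\eps^4\big(P(y)+c_4\big)+O(\eps^5),
\]
where $c_4$ is a constant and
\[
P(y)=N^*\Big(\frac{(n\cdot y)^2}4-\frac{|y|^2}{16}\Big)-\frac{r^4}2\,y\cdot\nabla^2V(rn)y.
\]
So for $(U,A,B)=(Q,A_0,0)$ we have $\cE=\eps^4(P+c_4)Q+O(\eps^5)$.

Let $j\ge4$. Suppose that polynomials $U=Q+O(\eps^4)$, $A$ and $B$ have been found such that
\[
\cE=\eps^jF_j+O(\eps^{j+1}),\qquad \|U\|_2^2=N^*+\eps^j\mu_j+O(\eps^{j+1}).
\]
We add $\eps^jU_j$ to $U$, $\eps^{j-3}A_{j-3}$ to $A$, and $\eps^{j-4}B_{j-4}$ to $B$. This changes $\eps^2\cD U$ and $(\Phi-\eps^2G)U$ only at order $\eps^{j+2}$. Hence both terms of order $\eps^j$ are removed if
\begin{equation}\label{step}
LU_j=F_j-\frac12A_{j-3}\cdot yQ-\frac14B_{j-4}|y|^2Q,\qquad 2(U_j,Q)=-\mu_j.
\end{equation}
All potentials in \eqref{profile} are real. Therefore, before the correction,
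\[
\im\int\cE\,\overline U=\frac{\eps^2}2\cD\|U\|_2^2=O(\eps^{j+2}),
\]
which gives $(F_j,iQ)=0$. There is a unique $A_{j-3}$ which makes the right side of the first equation in \eqref{step} orthogonal to $\partial_1Q,\dots,\partial_dQ$. By Lemma \ref{linear}, that equation then has a solution $U_j\in\cS$ for every choice of $B_{j-4}$. Pairing it with $\Lambda Q$ and using \eqref{ker}, we get
\[
-2(U_j,Q)=(F_j,\Lambda Q)+\frac14B_{j-4}\|yQ\|_2^2.
\]
So the second equation in \eqref{step} determines $B_{j-4}$. All these choices are smooth in $q$, and the induction step is complete.

For $j=4$ we have $\mu_4=0$. Since $P$ is homogeneous of degree two and $(Q,\Lambda Q)=0$,
\[
(F_4,\Lambda Q)=-\int PQ^2=-\frac{\Delta P}{2d}\|yQ\|_2^2.
\]
Thus $B_0=\frac2d\Delta P$, which is \eqref{AB}.

We stop after the step $j=J$, and replace $U$ by $c\,\chi(\eps y)U$, where $c=c(\eps,q)>0$ makes the mass equal to $N^*$. For $f\in\cS$, the function $(1-\chi(\eps y))f$ and its images under $\eps\partial_\eps$ vanish in $\cS$ to infinite order as $\eps\to0$. Hence $c-1$, $\eps\partial_\eps c$ and $\nabla_qc$ are $O_J(\eps^{J+1})$. For $|\eps y|,|\eps y'|\le\frac12$ we have $|2n+\eps(y+y')|\ge1$ and $|rn+\eps ry|\le2r_0$. On this set the Taylor remainders of order $J$ in \eqref{Phi}, and their $y$-gradients, are bounded by $C_J\eps^{J+1}(1+|y|+|y'|)^{J+1}$. Since all coefficients belong to $\cS$, we obtain $\|\cE\|_{H^1}\le C_J\eps^{J+1}$. The proposition follows for small $\eps_J$. \qed

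\medskip
We next solve \eqref{ode}. For $t<0$ put $s=-\log|t|$ and
\[
X=(X_1,X_2,X_3,X_4)=\big(|t|^{-\frac12}e^{-\omega s\cJ}z,\ |t|^{\frac12}e^{-\omega s\cJ}w,\ |t|^{-\nu}\ell,\ |t|^{1-\nu}\beta\big).
\]
Let $\mathcal O$ be a small fixed ball centered at
\[
X_*=\big(\sqrt a\,e_1,\ \sqrt a\,(\omega\cJ-\tfrac12)e_1,\ 1,\ -\nu\big).
\]
For $X\in\mathcal O$ we have
\begin{equation}\label{sizes}
r\sim|t|^{1/2},\qquad \ell\sim|t|^\nu,\qquad \eps\sim|t|^\theta,\qquad |\eta|+|\sigma|\le C_0,
\end{equation}
and this fixes the constant $C_0$.

\begin{lem}\label{traj}
For every $J\ge4$ the system \eqref{ode} has a solution $\bar p(t)$, defined for small $t<0$, which satisfies $|\bar X(t)-X_*|\le|t|^\delta$ for some $\delta>0$.
\end{lem}

\noindent{\bf Proof.} The first four equations of \eqref{ode} do not contain $\gamma$. With $'=\frac d{ds}=|t|\frac d{dt}$, they read
\begin{align*}
X_1'&=(\tfrac12-\omega\cJ)X_1+X_2,& X_2'&=-(\tfrac12+\omega\cJ)X_2+|X_1|^{-3}e^{-\omega s\cJ}A,\\
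X_3'&=\nu X_3+X_4,& X_4'&=(\nu-1)X_4+|X_1|^{-4}X_3B.
\end{align*}
By Proposition \ref{approx} and \eqref{sizes}, this system has the form
\begin{equation}\label{FH}
X'=F(X)+H(s,X),\qquad |H|+|\nabla_XH|\le C_Je^{-\delta_0s}\ \hbox{ on }\mathcal O,\qquad \delta_0=\min\{\theta,\tfrac12\}.
\end{equation}
Here $F$ is obtained by replacing $A$ with $-\frac{N^*}2n$ and $B$ with $-\frac{(d-4)N^*}{4d}$, so it is smooth and independent of $s$ and $J$. The equation $F(X_*)=0$ reduces to
\[
\frac14+\omega^2=\frac{N^*}{2a^2},\qquad \nu(1-\nu)=\frac{(d-4)N^*}{4da^2},
\]
and these hold by \eqref{omega}.

Choose $\delta\in(0,\delta_0)$ such that no eigenvalue of $\nabla F(X_*)$ has real part $-\delta$. Then $\frac d{ds}-\nabla F(X_*)$ has a right inverse on the space of continuous functions with $\sup_{s\ge s_0}e^{\delta s}|Y(s)|<\infty$, and its norm is bounded independently of $s_0$. It is obtained by integrating from $s_0$ on the spectral subspace with real parts below $-\delta$, and from $\infty$ on the complementary one. On the unit ball of this space, the map
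\[
Y\mapsto F(X_*+Y)-\nabla F(X_*)Y+H(s,X_*+Y)
\]
has size and Lipschitz constant tending to zero as $s_0\to\infty$. The contraction principle gives $\bar X=X_*+Y$, and $\bar\gamma$ is found by integration. \qed

\section{Limit Behavior of Solutions as $t\nearrow0$}

In this section we show that, for large $J$, the function $\bR(\bar p(t))$ is close to an exact solution. We work on an interval $[t_0,0)$, where $|t_0|$ is small and may depend on $J$. Constants $C,c$ do not depend on $J$, while $C_J$ may. This convention is possible because the terms in Proposition \ref{approx} which depend on $J$ carry an extra power of $\eps$. We use the norm
\[
\|f\|_\ell^2=\|f\|_2^2+\ell^2\|\nabla f\|_2^2.
\]
Thus $\|\bR\|_2^2=2N^*$, $\|\bR\|_\ell\le C$ and $\|\Psi\|_\ell\le C\eps^J$.

For $f\in\cS$, let $\cT f$ be the sum of the function
\[
\ell^{-d/2}e^{i\gamma+\frac i2w\cdot(x-z)}\chi(\eps y)f(y),\qquad y=\frac{x-z}\ell,
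\]
and its reflection in the origin. Define
\[
Y_0=\partial_\gamma\bR=i\bR,\qquad Y_k=\ell\partial_{z_k}\bR\ \ (1\le k\le d),\qquad Y_{d+1}=\ell\partial_\ell\bR.
\]
On functions of $(\eps,q)$, the operators $\ell\partial_{z_k}$, $\ell\partial_\ell$, $\eps\ell^{-1}\partial_w$ and $\eps^2\ell^{-1}\partial_\beta$ are combinations of $\eps\partial_\eps$ and $\nabla_q$ with bounded coefficients. Hence \eqref{ansatz} and Proposition \ref{approx} give, in the norm $\|\cdot\|_\ell$,
\begin{equation}\label{expand}
\bR=\cT Q+O(\eps^2),\qquad Y_k=\cT\phi_k+O(\eps^2),\qquad \partial_w\bR=O(\ell),\qquad \partial_\beta\bR=O(\ell),
\end{equation}
where
\[
\phi_0=iQ,\qquad \phi_k=-\partial_kQ-\frac i2\eps\eta_kQ\ \ (1\le k\le d),\qquad \phi_{d+1}=-\Lambda Q.
\]

Fix $T\in(t_0,0)$, and let $u=u_T$ be the solution of \eqref{eq} with $u(T)=\bR(\bar p(T))$. It is even, has mass $2N^*$, and belongs to $C(H^2)\cap C^1(L^2)$. No constant below depends on $T$. For $t\le T$ we write
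\[
u(t)=\bR(p(t))+h(t),\qquad e(t)=\|h(t)\|_\ell,\qquad p(T)=\bar p(T).
\]
We require $w$ and $\beta$ to satisfy their equations in \eqref{ode} exactly. The remaining parameters will satisfy theirs up to the errors
\[
m_0=\ell^2(\dot\gamma-\Gamma),\qquad m_k=\ell(\dot z_k-w_k)\ \ (1\le k\le d),\qquad m_{d+1}=\ell(\dot\ell-\beta).
\]
Set $N_h=\cN(\bR+h)-\cN(\bR)$ and $S=-\Delta h+Vh-N_h$. Regarding $\Psi$ in \eqref{Psi} as a function of $p$, we obtain
\begin{equation}\label{heq}
\partial_th=-iS+\ell^{-2}\Big(i\Psi-\sum_{k=0}^{d+1}m_kY_k\Big).
\end{equation}
The next three lemmas hold on any interval ending at $T$ on which
\begin{equation}\label{boot}
e\le\eps^2\qquad\hbox{and}\qquad X\in\mathcal O.
\end{equation}

\begin{lem}\label{mod}
As long as \eqref{boot} holds, one can choose $p(t)$ of class $C^1$ so that
\begin{equation}\label{orth}
(h,\cT\psi_k)=0\ \ \hbox{for}\ \ 0\le k\le d+1.
\end{equation}
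Moreover,
\begin{equation}\label{mest}
|m|\le C(e+\eps^J)\le C\eps^2,\qquad |(h,\cT Q)|\le C\eps^2e.
\end{equation}
\end{lem}

\noindent{\bf Proof.} Since $h(T)=0$, it suffices to impose $\frac d{dt}(h,\cT\psi_k)=0$. We have $\ell^2\|\partial_t\cT\psi_k\|_2\le C(1+|m|)$, and $\ell^2|(iS,\cT\psi_k)|\le Ce$ by \eqref{lip}. By \eqref{heq}, these conditions therefore form a linear system
\[
\sum_{l=0}^{d+1}\big[(Y_l,\cT\psi_k)+O(e)\big]m_l=O(e+\eps^J),\qquad 0\le k\le d+1.
\]
By \eqref{expand}, its matrix differs by $O(\eps)$ from a fixed invertible diagonal matrix. Solving for $m$, we obtain an ordinary differential equation for $p$ whose right side is continuous in $t$ and smooth in $p$. This defines $p(t)$ and proves the first estimate in \eqref{mest}. Finally, $\|u\|_2=\|\bR\|_2$ gives $2(h,\bR)=-\|h\|_2^2$. The second estimate follows from \eqref{expand} and \eqref{boot}. \qed

\medskip
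In particular, $|\dot z|\le Cr^{-1}$, $|\dot w|\le Cr^{-3}$ and $|\dot\ell|\le C\ell r^{-2}$. We introduce the odd vector field
\[
\ba(t,x)=w\Big[\chi\Big(\frac{x-z}{2r}\Big)-\chi\Big(\frac{x+z}{2r}\Big)\Big].
\]
It equals $\pm w$ on the balls $\{|x\mp z|\le r/2\}$ and is supported in $\{|x|\le2r\}$, where $V$ is smooth. It satisfies
\begin{equation}\label{abound}
|\nabla^j\ba|\le Cr^{-1-j}\ \ (0\le j\le3),\qquad |\partial_t\ba|\le Cr^{-3}.
\end{equation}
Define the antisymmetric operators
\[
\cA=\ba\cdot\nabla+\tfrac12\dv\ba,\qquad \cB=i\ell^{-2}-\cA,
\]
and the functional
\[
\cH=\frac12\int\big(|\nabla h|^2+(V+\ell^{-2})|h|^2\big)dx+\frac12(i\cA h,h)-\cG(\bR,h).
\]
Here, with $\rho=\re(\bR\bar h)$,
\begin{equation}\label{G}
\cG(\bR,h)=\frac12D(|\bR|^2,|h|^2)+D(\rho,\rho)+D(\rho,|h|^2)+\frac14D(|h|^2,|h|^2)
\end{equation}
is the part of $\frac14D(|\bR+h|^2,|\bR+h|^2)$ which is at least quadratic in $h$. Its gradients with respect to $h$ and $\bR$ are $N_h$ and $N_h-\cN'(\bR)h$, respectively. By \eqref{quad},
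\begin{equation}\label{Nh}
\|N_h-\cN'(\bR)h\|_2\le C\ell^{-2}e^2.
\end{equation}

\begin{lem}\label{pos}
Under \eqref{boot}, we have $c\,e^2\le\ell^2\cH\le Ce^2$.
\end{lem}

\noindent{\bf Proof.} The upper bound follows from \eqref{quad} and \eqref{abound}. For the lower bound, put $f(x)=e^{-i\gamma}\ell^{d/2}h(\ell x)$, so that $\|f\|_{H^1}=e$. Let $\zeta=z/\ell$, so that $|\zeta|=\eps^{-1}$, and let $Q_\pm(x)=\chi(\eps(x\mp\zeta))Q(x\mp\zeta)$. Under the same rescaling $\bR$ becomes $Q_++Q_-+O(\eps)$ in $H^1$.

The terms of $\ell^2\cH$ containing $V$ or $\cA$, and the terms of degree three or four in $h$, are $O(\eps e^2)$. The supports of $Q_+$ and $Q_-$ are at distance at least $\eps^{-1}$, so $D(Q_+\re f,Q_-\re f)=O(\eps^2e^2)$. Hence
\[
2\ell^2\cH=\|f\|_{H^1}^2-\sum_\pm\Big[D(Q_\pm^2,|f|^2)+2D(Q_\pm\re f,Q_\pm\re f)\Big]+O(\eps e^2).
\]
Choose smooth $\varphi_\pm$ with $\varphi_+^2+\varphi_-^2=1$, $|\nabla\varphi_\pm|\le C\eps$, and $\varphi_\pm=1$ on $\{|x\mp\zeta|\le|\zeta|/2\}$. Put $f_\pm=(\varphi_\pm f)(\cdot\pm\zeta)$. Then $\sum_\pm\|f_\pm\|_{H^1}^2=e^2+O(\eps^2e^2)$. Using $\cK[Q^2]\le C\langle y\rangle^{-2}$ and the decay of $Q$, we obtain
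\[
2\ell^2\cH=(Lf_+,f_+)+(Lf_-,f_-)+O(\eps e^2).
\]
Since $h$ is even, the two halves of $\cT\psi$ contribute equally to $(h,\cT\psi)$. So \eqref{orth} and \eqref{mest} show that $(f_\pm,Q)$ and all $(f_\pm,\psi_k)$ are $O(\eps e)$. The lower bound now follows from \eqref{coer}. \qed

\begin{lem}\label{energy}
Under \eqref{boot}, we have
\[
\Big|\frac{d\cH}{dt}\Big|\le\frac C{\ell^2r^2}\big(e^2+\eps^{J-2}e\big).
\]
\end{lem}

\noindent{\bf Proof.} The gradient of $\cH$ with respect to $h$ is $S-i\cB h$, and $(S-i\cB h,-iS)=(\cB h,S)$. By \eqref{heq}, we therefore have $\frac{d\cH}{dt}=I_1+\dots+I_5$, where
\begin{align*}
I_1&=-(\cA h,-\Delta h+Vh),\\
I_2&=-(N_h,\cB h)-\big(N_h-\cN'(\bR)h,\cB\bR\big),\\
I_3&=-\big(N_h-\cN'(\bR)h,\partial_t\bR-\cB\bR\big),\\
I_4&=-\ell^{-3}\dot\ell\,\|h\|_2^2-\tfrac12\im\int\bar h\,\partial_t\ba\cdot\nabla h,\\
I_5&=\ell^{-2}\Big(S-i\cB h,\ i\Psi-\sum_km_kY_k\Big).
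\end{align*}

(1). Integration by parts gives
\[
I_1=-\int\partial_j\ba_k\re(\partial_jh\,\partial_k\bar h)+\frac14\int(\Delta\dv\ba)|h|^2+\frac12\int(\ba\cdot\nabla V)|h|^2,
\]
with summation over $j,k$. By \eqref{abound} and $|\dot\ell|\le C\ell r^{-2}$, we get $|I_1|+|I_4|\le C\ell^{-2}r^{-2}e^2$.

(2). The term $-I_2$ is the derivative of $\cG$ at $(\bR,h)$ in the direction $(\cB\bR,\cB h)$. In this direction, each density $\varrho\in\{|\bR|^2,\rho,|h|^2\}$ has derivative $-\dv(\ba\varrho)$. For two such densities,
\[
D\big(\dv(\ba\varrho_1),\varrho_2\big)+D\big(\varrho_1,\dv(\ba\varrho_2)\big)=2\iint\frac{(\ba(x)-\ba(x'))\cdot(x-x')}{|x-x'|^4}\varrho_1(x)\varrho_2(x')\,dxdx'.
\]
To see this, replace $|x|^{-2}$ by $(|x|^2+\tau)^{-1}$, integrate by parts, and let $\tau\searrow0$. The right side is bounded by $2\|\nabla\ba\|_\infty D(|\varrho_1|,|\varrho_2|)$. Every term of \eqref{G} contains at least two factors $h$, so \eqref{quad} and \eqref{abound} give $|I_2|\le C\ell^{-2}r^{-2}e^2$.

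(3). By \eqref{ode} and \eqref{mest},
\[
\ell^2\dot\gamma=1+O(\eps^2),\qquad \ell\dot z=\eps\eta+O(\eps^2),\qquad |\ell\dot\ell|+\ell^3|\dot w|+\ell^3|\dot\beta|\le C\eps^2.
\]
Hence \eqref{expand} gives, in $L^2$,
\[
\ell^2\partial_t\bR=i\bR-\eps\,\cT(\eta\cdot\nabla Q)+O(\eps^2).
\]
Since $\ba=\pm w$ on the two parts of the support of $\bR$, we also have $\ell^2\cA\bR=\eps\,\cT(\eta\cdot\nabla Q)+O(\eps^2)$. Thus $\|\partial_t\bR-\cB\bR\|_2\le Cr^{-2}$, and \eqref{Nh} yields $|I_3|\le C\ell^{-2}r^{-2}e^2$.

(4). We have $|(S-i\cB h,f)|\le C\ell^{-2}e\|f\|_\ell$ for all $f\in H^1$. So the part of $I_5$ containing $\Psi$ is at most $C\ell^{-4}\eps^Je=C\ell^{-2}r^{-2}\eps^{J-2}e$. For the remaining part we claim that
\begin{equation}\label{claim}
|(S-i\cB h,Y_k)|\le C\ell^{-2}\eps^2e,\qquad 0\le k\le d+1.
\end{equation}
By \eqref{expand}, \eqref{Nh} and \eqref{boot}, we may replace $Y_k$ by $\cT\phi_k$, and $S-i\cB h$ by $\cL h$, where
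\[
\cL=-\Delta+V+\ell^{-2}+i\cA-\cN'(\cT Q).
\]
This operator is symmetric. On the support of the first bubble we use the identity
\[
(-\Delta+iw\cdot\nabla)\big(e^{\frac i2w\cdot x}f\big)=e^{\frac i2w\cdot x}\big(-\Delta-\tfrac14|w|^2\big)f,
\]
and on the second we use its reflection. The quantities $\ell^2|w|^2$ and $\ell^2V$ are $O(\eps^2)$. So is $\ell^2|x-x'|^{-2}$ when $x$ and $x'$ lie in different bubbles. Therefore
\[
\ell^2\cL\,\cT\phi_k=\cT(L\phi_k)+O(\eps^2)\ \ \hbox{in}\ L^2.
\]
By \eqref{ker}, $L\phi_k=0$ for $k\le d$ and $L\phi_{d+1}=2Q$. The second estimate in \eqref{mest} now proves \eqref{claim}. With the first estimate in \eqref{mest}, we conclude that $|I_5|\le C\ell^{-2}r^{-2}(e^2+\eps^{J-2}e)$, and the lemma follows. \qed

\medskip
We can now close the estimates. Write $\bar\bR(t)=\bR(\bar p(t))$.

\begin{prop}\label{uniform}
If $J$ is large enough, there is $t_0<0$ such that for every $T\in(t_0,0)$ the solution $u_T$ exists on $[t_0,T]$ and satisfies there
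\begin{equation}\label{unif}
\|u_T(t)-\bar\bR(t)\|_{\bar\ell(t)}\le C_J|t|^{(J-6)\theta},\qquad \|x(u_T(t)-\bar\bR(t))\|_2\le C_J|t|^{(J-8)\theta}.
\end{equation}
\end{prop}

\noindent{\bf Proof.} We use the following form of Gronwall's lemma. Suppose that $Z\ge0$ is absolutely continuous, $Z(T)=0$, and
\[
|\dot Z|\le C_1|t|^{-1}Z+C_J|t|^{\alpha-1},\qquad \alpha\ge C_1+1.
\]
Then $Z(t)\le C_J|t|^\alpha$ for $t\le T$, as one sees by differentiating $|t|^{-C_1}Z$.

Consider the maximal subinterval of $[t_0,T]$, ending at $T$, on which $u$ and $p$ exist and \eqref{boot} holds. By Lemmas \ref{pos} and \ref{energy}, \eqref{sizes} and Young's inequality,
\[
\Big|\frac d{dt}(\ell^2\cH)\Big|\le\frac{C_1}{|t|}\,\ell^2\cH+C_J|t|^{2(J-2)\theta-1},
\]
where $C_1$ is independent of $J$. For large $J$, we deduce from this and \eqref{mest} that
\begin{equation}\label{ebound}
e+|m|\le C_J|t|^{(J-2)\theta}.
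\end{equation}
The vector $X$ satisfies \eqref{FH} up to an error of size $C\eps^{-2}|m|$. For small $|t_0|$, the Lipschitz constant of $F+H$ on $\mathcal O$ is bounded independently of $J$. So, for large $J$, the same lemma gives
\begin{equation}\label{Xbound}
|X-\bar X|\le C_J|t|^{(J-4)\theta}.
\end{equation}
We fix such a $J$, with also $(J-8)\theta\ge1$ and $J\ge9$, and then take $|t_0|$ small. By \eqref{ebound}, \eqref{Xbound} and Lemma \ref{traj}, the conditions \eqref{boot} are then strictly improved. They also keep $u$ bounded in $H^1$. Hence they hold on all of $[t_0,T]$.

Next, $|\dot\gamma-\dot{\bar\gamma}|\le C\ell^{-2}(|X-\bar X|+|m|)$ and $\ell^{-2}\sim|t|^{-1-2\theta}$. Thus $|\gamma-\bar\gamma|\le C_J|t|^{(J-6)\theta}$. By \eqref{expand},
\[
\|\bR(p)-\bR(\bar p)\|_{\bar\ell}\le C\big(|\gamma-\bar\gamma|+\eps^{-1}|X-\bar X|\big),
\]
and the first estimate in \eqref{unif} follows.

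Finally, the difference $W=u-\bar\bR$ solves
\[
i\partial_tW+\Delta W-VW+\cK[|u|^2]W=f,\qquad f=-\cK\big[|u|^2-|\bar\bR|^2\big]\bar\bR-\bar\ell^{-2}\Psi(\bar p),
\]
with $W(T)=0$. The function $f$ is supported in the unit ball, and $\|f\|_2\le C_J\bar\ell^{-2}|t|^{(J-6)\theta}$ by \eqref{quad}. The potentials on the left side are real. So for $\varphi=\min\{|x|,M\}$ with any $M>0$,
\[
\Big|\frac d{dt}\|\varphi W\|_2\Big|\le2\|\nabla W\|_2+\|f\|_2\le C_J|t|^{(J-8)\theta-1}.
\]
Integrating from $T$ and letting $M\to\infty$, we obtain the second estimate in \eqref{unif}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm1}.} Take $T_j\nearrow0$. By \eqref{unif}, the functions $u_{T_j}(t_0)$ are bounded in $H^1$ and have bounded variance. So a subsequence converges in $L^2$ to an even function $u_0\in H^1$ of mass $2N^*$. On each compact subinterval of $[t_0,0)$, the solutions $u_{T_j}$ are bounded in $H^1$. By \eqref{lip} and Gronwall's lemma, they converge there uniformly in $L^2$.

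The limit $u$ is locally bounded in $H^1$ and solves \eqref{eq}. By \eqref{lip} again, it coincides with the maximal $H^1$ solution with $u(t_0)=u_0$, which therefore exists on $[t_0,0)$. By weak lower semicontinuity, $u$ satisfies \eqref{unif} on $[t_0,0)$.

Let $\ell,z,\gamma$ be the corresponding components of $\bar p$. Then \eqref{law} is Lemma \ref{traj}. By \eqref{ansatz} and Proposition \ref{approx}, $\bar\bR$ differs from the sum of the two bubbles in \eqref{dec} by $O(\eps)$ in the norm $\|\cdot\|_\ell$. Together with \eqref{unif} and $\eps\sim|t|^{\nu-1/2}$, this proves \eqref{dec}. Moreover,
\[
\ell^2\|\nabla\bar\bR\|_2^2\to2\|\nabla Q\|_2^2=2N^*,\qquad r^{-2}\|x\bar\bR\|_2^2\to2N^*\qquad\hbox{as }t\nearrow0.
\]
Since $\|x(u-\bar\bR)\|_2=O(|t|)$, the limits \eqref{rate} follow, and the proof is complete. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm2}.} Let $u$ be given by Theorem \ref{thm1} with $V=0$. Since $u(t_0)$ has finite variance, $xu$ is continuous in time with values in $L^2$, see \cite{C}. By the pseudo-conformal symmetry,
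\[
v(t,x)=t^{-d/2}e^{i|x|^2/(4t)}u\Big(-\frac1t,\frac xt\Big),\qquad t\ge t_1:=-\frac1{t_0},
\]
is an $H^1$ solution of \eqref{eq} with mass $2N^*$. It satisfies
\[
\|xv(t)\|_2=t\,\|xu(-1/t)\|_2,\qquad \|\nabla v(t)\|_2=\Big\|\Big(\frac1t\nabla+\frac i2x\Big)u(-1/t)\Big\|_2.
\]
By \eqref{rate}, $t^{-1}\|\nabla u(-1/t)\|_2=(\sqrt{2N^*}+o(1))t^{\nu-1}$, while $\|xu(-1/t)\|_2=O(t^{-1/2})$. Since $\nu>\frac12$, the first two limits in the theorem follow.

For $\phi\in L^1\cap L^2$, the dispersive estimate gives $\|e^{it\Delta}\phi\|_{L^2(|x|\le t^{3/4})}\le Ct^{-d/8}\|\phi\|_1$. On the other hand, $\|v(t)\|_{L^2(|x|\ge t^{3/4})}\le Ct^{-1/4}$. Hence $\int v(t)\,\overline{e^{it\Delta}\phi}\,dx\to0$, and by density $e^{-it\Delta}v(t)\rightharpoonup0$.

If $d\ge5$, then $\nu<1$, so $\|\nabla v(t)\|_2\to0$, and (i) follows from the Sobolev inequality and interpolation. If $d=3$, we obtain (ii) by taking $\nu=1+\kappa$. \qed

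\begin{thebibliography}{99}
\bibitem{C} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes in Mathematics 10, Amer. Math. Soc., 2003.

\bibitem{CL} T. Cazenave and P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982), 549--561.

\bibitem{GSW} J. G\'omez, T. Schmid and Y. Wu, Multisoliton solutions and blow up for the $L^2$-critical Hartree equation, arXiv:2501.18398.

\bibitem{GY} G. Gu and Z. Yang, Ground state uniqueness and quantitative stability for the mass-critical Hartree equation, arXiv:2611.01013.

\bibitem{GLW} Y. Guo, Y. Luo and Z.-Q. Wang, Limit behavior of mass critical Hartree minimization problems with steep potential wells, J. Math. Phys. 59 (2018), 061504.

\bibitem{KLR} J. Krieger, E. Lenzmann and P. Rapha\"el, On stability of pseudo-conformal blowup for $L^2$-critical Hartree NLS, Ann. Henri Poincar\'e 10 (2009), 1159--1205.

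\bibitem{KMR} J. Krieger, Y. Martel and P. Rapha\"el, Two-soliton solutions to the three-dimensional gravitational Hartree equation, Comm. Pure Appl. Math. 62 (2009), 1501--1550.

\bibitem{KK} B. Kwak and S. Kwon, A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation, arXiv:2602.21968.

\bibitem{LMR} S. Le Coz, Y. Martel and P. Rapha\"el, Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation, Rev. Mat. Iberoam. 32 (2016), 795--833.

\bibitem{MMZ} Z. Ma, C. Miao and J. Zheng, Classification of minimal-mass blowup solutions to the mass-critical Hartree equation at the $L^2$-critical level, arXiv:2610.15460.

\bibitem{MaR} Y. Martel and P. Rapha\"el, Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 701--737.

\bibitem{M} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. 129 (1990), 223--240.

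\bibitem{MR} F. Merle and P. Rapha\"el, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation, J. Amer. Math. Soc. 19 (2006), 37--90.

\bibitem{MV} V. Moroz and J. Van Schaftingen, Groundstates of nonlinear Choquard equations: existence, qualitative properties and decay asymptotics, J. Funct. Anal. 265 (2013), 153--184.

\bibitem{R} P. Rapha\"el, Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation, Math. Ann. 331 (2005), 577--609.

\bibitem{RS} P. Rapha\"el and J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. 24 (2011), 471--546.

\bibitem{SW} T. Schmid and Y. Wu, work on soliton clusters for the four-dimensional Hartree equation (2026), as described in \cite[Section 1]{GY}.

\bibitem{W} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985), 472--491.

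\bibitem{YRZ} K. Yang, S. Roudenko and Y. Zhao, Stable blow-up dynamics in the $L^2$-critical and $L^2$-supercritical generalized Hartree equation, arXiv:2002.05830.
\end{thebibliography}

\end{document}
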